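\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{quest}{Question}

\let\setminus=\smallsetminus
\let\emptyset=\varnothing

\begin{document}
\title[Minimum degree of colour-critical graphs]{On the minimum degree of colour-critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a problem of Erd\H os, who asked for the largest minimum degree $g(n,k)$ of a $k$-critical graph on $n$ vertices. We solve this problem asymptotically for every $k\geq 40$ by showing that
$g(n,k)=\frac{k-6}{k-5}n-O(n^{8/9})$.

The classical construction of Dirac gives a minimum degree of about $(1-1/\lfloor k/3\rfloor)n$, while the work of Stiebitz and of Luo, Ma, and Yang gives an upper bound slightly below $(1-1/(k-2))n$. Our lower bound holds for all $k\geq 13$ and uses the chromatic number of Schrijver graphs. The matching upper bound combines a dimension argument with a partition of the vertices according to their neighbours in a suitable clique.
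\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}
All graphs are finite and simple, and $[t]=\{1,\dots,t\}$. We write $\chi(G)$ for the \emph{chromatic number} and $\delta(G)$ for the \emph{minimum degree} of a graph $G=(V,E)$. The graph $G$ is \emph{$k$-critical} if $\chi(G)=k$ and every proper subgraph of $G$ is $(k-1)$-colourable. A \emph{bridge} is an edge that lies on no cycle. For $U\subseteq V$ we let $G[U]$ be the subgraph induced on $U$, and $N(U)$ is the set of vertices adjacent to \emph{all} vertices of $U$. Constants implicit in asymptotic notation may depend on $k$.

It will be convenient to work with
\[
	D=D(G)=|V|-\delta(G)\,.
\]
Every vertex has at most $D$ non-neighbours, where we count the vertex itself. In particular, independent sets have at most $D$ elements, and we call
\[
	d(A)=D-|A|\geq 0
\]
the \emph{deficiency} of an independent set $A$. We will often use that every vertex of $A$ has at most $d(A)$ non-neighbours outside $A$.

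\subsection{Edge densities of critical graphs}
The $3$-critical graphs are the odd cycles, but for $k\geq 4$ critical graphs can be dense. In 1949 Erd\H os asked for the largest number $f(n,k)$ of edges of a $k$-critical graph on $n$ vertices (see~\cite{CG,JT}). Dirac~\cite{D} observed that the join of two odd cycles of equal length is $6$-critical and has more than $n^2/4$ edges. Toft~\cite{T70} showed that $f(n,k)$ is quadratic for every $k\geq4$, and for large $k$ his graphs have edge density about $1-3/k$. Pegden~\cite{P} solved the corresponding problem for triangle-free graphs asymptotically for all $k\geq 6$.

In the other direction, Stiebitz~\cite{St} proved that for large $n$ the Tur\'an graph with $k-2$ classes has more than $f(n,k)$ edges. Luo, Ma, and Yang~\cite{LMY} improved this to
\begin{equation}\label{eq:LMY}
	f(n,k)\leq \Big(1-\frac1{k-2}-\frac1{18(k-1)^2}\Big)\frac{n^2}{2}\,.
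\end{equation}

\subsection{Minimum degrees of critical graphs}
Dense critical graphs are usually built with the help of auxiliary vertices of small degree. Dirac's graph is an exception, since all its degrees exceed $n/2$. This leads to the function
\[
	g(n,k)=\max\big\{\delta(G)\colon G\text{ is $k$-critical and }|V(G)|=n\big\}\,.
\]
Erd\H os asked how large $g(n,k)$ is and, in particular, whether $g(n,4)$ is linear in~$n$ (see the problem on critical graphs with large minimum degree in~\cite{CG}, and also~\cite{JT}). Simonovits~\cite{Si} and Toft~\cite{T72} found $4$-critical graphs whose minimum degree has order~$n^{1/3}$.

For $k\geq 6$ the function is known to reach linear size, and the problem is to find the constant. Joining $\lfloor k/3\rfloor$ odd cycles of equal length and at most two single vertices, and applying~\eqref{eq:LMY}, gives
\[
	1-\frac{1}{\lfloor k/3\rfloor}
	\leq\limsup_{n\to\infty}\frac{g(n,k)}n
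	\leq 1-\frac1{k-2}-\frac1{18(k-1)^2}\,.
\]
These are the best bounds that we know of in the literature. We show that the limit exists and determine it for all but finitely many $k$.

\begin{thm}\label{thm:main}
	For every integer $k\geq 40$ we have
	\[
		\lim_{n\to\infty}\frac{g(n,k)}{n}=\frac{k-6}{k-5}\,.
	\]
	More precisely, the following statements hold.
	\begin{enumerate}[label=\upshape(\roman*)]
	\item\label{it:upper} If $k\geq 40$ and $n\geq 216k$, then $g(n,k)\leq\frac{k-6}{k-5}n$.
	\item\label{it:lower} If $k\geq 13$, then $g(n,k)\geq\frac{k-6}{k-5}n-O(n^{8/9})$.
	\end{enumerate}
\end{thm}

Some restriction on $k$ is necessary, because Dirac's graph shows that the formula fails for $k=6$. Our arguments do not determine $g(n,k)$ for $k<40$, and they say nothing about $k\in\{4,5\}$. We did not optimise the constant $40$, which suggests the following question.

\begin{quest}
	For which $k$ does $g(n,k)/n$ tend to $\frac{k-6}{k-5}$?
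\end{quest}

We also have no reason to believe that the exponent $8/9$ is best possible.

\begin{quest}
	What is the order of magnitude of $\frac{k-6}{k-5}n-g(n,k)$ for fixed large $k$?
\end{quest}

\section{Preliminary observations}
Throughout the paper we set $t=k-5$. Thus $k$-critical graphs are the minimal graphs that cannot be coloured with $t+4$ colours.

\subsection{Large independent sets in critical graphs}
We start with a bound on the number of edges that can be bridges in a given collection of induced subgraphs. The use of linear algebra for bounding the size of critical structures goes back at least to Lov\'asz~\cite{L}.

\begin{prop}\label{prop:bridge}
	Let $F$ be a bipartite graph with classes $A$ and $B$, and let $\mathcal S$ and $\mathcal T$ be families of subsets of $A$ and $B$, respectively. If every edge of $F$ is a bridge of $F[S\cup T]$ for some $S\in\mathcal S$ and $T\in\mathcal T$, then $|E(F)|\leq|B||\mathcal S|+|A||\mathcal T|$.
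\end{prop}
\begin{proof}
	Consider the sets $E'\subseteq E(F)$ in which every vertex of $A$ sends an even number of edges to every $T\in\mathcal T$, and every vertex of $B$ sends an even number of edges to every $S\in\mathcal S$. They are the solutions of $|B||\mathcal S|+|A||\mathcal T|$ homogeneous linear equations over $\mathbb F_2$. If the asserted bound fails, then there is a nonempty solution $E'$. For all $S\in\mathcal S$ and $T\in\mathcal T$ the edges of $E'$ inside $S\cup T$ form a graph with even degrees. Hence each of them lies on a cycle of $F[S\cup T]$, and any edge of $E'$ contradicts the assumption.
\end{proof}

We deduce that two independent sets of small deficiency need more colours than one might expect. The recolouring step in the proof appears in the key lemma of Luo, Ma, and Yang~\cite[Lemma~2.1]{LMY}. Proposition~\ref{prop:bridge} allows us to use it when one more colour is available.

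\begin{prop}\label{prop:pair}
	Let $A$ and $B$ be disjoint independent sets in a $(t+5)$-critical graph~$G$. If both $A'\subseteq A$ and $B'\subseteq B$ have at least $3(d(A)+d(B)+2)$ elements, then
	\[
		\chi\big(G[N(A'\cup B')]\big)\leq t-1\,.
	\]
\end{prop}
\begin{proof}
	Suppose that the conclusion fails. Write $d_A=d(A)$ and $d_B=d(B)$. We may assume that $d_B\leq d_A$ and, after passing to subsets, that
	\[
		|A'|=|B'|=a=3(d_A+d_B+2)\,.
	\]
	Let $F$ be the bipartite graph $G[A'\cup B']$. Let $R_A$ consist of the vertices outside $A$ with at least $(a-d_B-1)/2$ non-neighbours in $A'$, and let $R_B$ consist of the vertices outside $B$ with at least $(a-d_A-1)/2$ non-neighbours in $B'$. Counting non-adjacent pairs gives
	\begin{equation}\label{eq:R}
		|R_A|\leq\frac{2ad_A}{a-d_B-1}\qquad\text{and}\qquad|R_B|\leq\frac{2ad_B}{a-d_A-1}\,.
	\end{equation}
	We check that Proposition~\ref{prop:bridge} applies to $F$ and the families
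	\[
		\mathcal S=\{N(z)\cap A'\colon z\in R_A\}\qquad\text{and}\qquad
		\mathcal T=\{N(z)\cap B'\colon z\in R_B\}\,.
	\]

	Let $uw$ be an edge with $u\in A'$ and $w\in B'$, and fix a proper $(t+4)$-colouring of $G-uw$. The vertices $u$ and $w$ have the same colour, say $0$. At least $t$ colours occur on $N(A'\cup B')$, so at most four colours occur on $A'\cup B'$. Colour $0$ occurs at most $d_B+1$ times on $A'$ and at most $d_A+1$ times on $B'$.

	Let $\alpha$ and $\beta$ be most frequent non-zero colours on $A'$ and $B'$, respectively. Then $\alpha$ occurs at least $(a-d_B-1)/3>d_B$ times on $A'$, and so it is absent from $B'$. Hence $\beta$ occurs at least $(a-d_A-1)/2>d_A$ times on $B'$, and so it is absent from $A'$. This in turn shows that $\alpha$ occurs at least $(a-d_B-1)/2$ times on $A'$.

	The vertex $u$ has a neighbour $z$ of colour $\alpha$, since otherwise recolouring $u$ would give a proper $(t+4)$-colouring of $G$. As $A$ is independent, we have $z\notin A$ and thus $z\in R_A$. Likewise, $w$ has a neighbour $z'\in R_B$ of colour $\beta$. Put $S=N(z)\cap A'$ and $T=N(z')\cap B'$. Neither $\alpha$ nor $\beta$ occurs on $S\cup T$, so $F[S\cup T]-uw$ is properly coloured with at most two colours. A path from $u$ to $w$ in this graph would have odd length, although its ends have the same colour. Therefore $uw$ is a bridge of $F[S\cup T]$, as required.

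	Proposition~\ref{prop:bridge} now gives $a(a-d_B)\leq|E(F)|\leq a(|R_A|+|R_B|)$. The numbers $x=(d_A+1)/a$ and $y=(d_B+1)/a$ satisfy $x+y=1/3$, $y\leq 1/6$, and $xy\leq1/36$. By~\eqref{eq:R} we arrive at the contradiction
	\[
		\frac56\leq 1-y\leq\frac{2x}{1-y}+\frac{2y}{1-x}=\frac{4/9+4xy}{2/3+xy}\leq\frac45\,.\qedhere
	\]
\end{proof}

We will apply this in the following averaged form.

\begin{prop}\label{prop:average}
	Let $G$ be $(t+5)$-critical with $D\geq216$. For some $r\geq2$ let $A_1,\dots,A_r$ be disjoint independent sets with subsets $A_i'\subseteq A_i$. If $\chi(G[N(A'_i\cup A'_j)])\geq t$ for all $i\neq j$, then
	\[
		\sum_{i=1}^r\big(4d(A_i)+|A_i\setminus A_i'|\big)>\frac59(r-1)D\,.
	\]
\end{prop}
\begin{proof}
	Otherwise two of the summands, say the first two, are at most $5D/9$. Then
	\[
		4d(A_1)+|A_1\setminus A_1'|+3d(A_2)\leq\frac74\cdot\frac59D=\frac{35}{36}D\leq D-6\,,
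	\]
	which means that $|A'_1|\geq3(d(A_1)+d(A_2)+2)$. The same bound holds for $|A_2'|$, and this contradicts Proposition~\ref{prop:pair}.
\end{proof}

\subsection{Three building blocks}
In the construction for the lower bound every vertex has a \emph{type} from $[t]$. We use the colours $1,\dots,t$ and four \emph{spare} colours, which form the set
\[
	\Sigma=\{0,\alpha,\beta,\gamma\}\,.
\]
The \emph{own colour} of a vertex is its type, and a colouring is \emph{typed} if every vertex has its own colour or a spare one. A \emph{list} is a subset of $\Sigma$. A colouring \emph{respects} the list of a vertex if this vertex has its own colour or a colour from its list. In particular, an empty list forces the own colour.

A \emph{selector} of length $L\geq1$ consists of a path $x_0y_1x_1\dots y_Lx_L$ and further vertices, called \emph{guards}, whose neighbourhoods partition $\{x_0,\dots,x_L\}$ into nonempty sets. So the number of guards can be any integer between $1$ and $L+1$. All vertices of a selector have the same type. The \emph{standard lists} are $\emptyset$ for the guards, $\{\gamma\}$ for $x_0$, $\{\alpha\}$ for $x_L$, and $\{\alpha,\gamma\}$ for all other vertices. A colouring \emph{selects} $y_a$ if $y_a$ has its own colour.

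\begin{prop}\label{prop:selector}
	The following holds for proper colourings of a selector that respect the standard lists.
	\begin{enumerate}[label=\upshape(\roman*)]
	\item Every such colouring selects some $y_a$.
	\item For every $a\in[L]$ there is such a colouring that selects only $y_a$.
	\item After deleting any one vertex there is such a colouring that selects nothing.
	\end{enumerate}
\end{prop}
\begin{proof}
	The guards force every $x_a$ to have colour $\alpha$ or $\gamma$. Since $x_0$ and $x_L$ differ, there is some $a$ for which $x_{a-1}$ and $x_a$ differ, and then $y_a$ is selected. For the other statements, note that deleting a vertex of the path leaves paths that contain at most one of $x_0$ and $x_L$ each. They can be coloured alternately with $\alpha$ and $\gamma$. This gives (ii), and it gives (iii) for the vertices of the path. If a guard is deleted, then we give one of its neighbours its own colour and treat the rest of the path in the same way.
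\end{proof}

The second building block attaches two selectors to the rows and columns of a grid. Product constructions of this kind are familiar from the work on dense critical graphs~\cite{T70,P}. A \emph{block} is an independent set $Q=\{q_{ac}\colon a,c\in[L]\}$ whose vertices have the same type $i$. Let $i'=1$ if $i\neq1$, and let $i'=2$ otherwise. The \emph{module} $M_Q$ consists of $Q$ and
\begin{itemize}
\item a selector of type $i$ and length $L$, whose vertex $y_a$ is joined to the row $\{q_{ac}\colon c\in[L]\}$ for every $a\in[L]$;
\item a selector of type $i'$ and length $L$, with path $x'_0y'_1x'_1\dots y'_Lx'_L$;
\item vertices $z_1,\dots,z_L$ of type $i'$, where $z_c$ is joined to $y'_c$ and to the column $\{q_{ac}\colon a\in[L]\}$.
\end{itemize}
The standard list of the vertices $q_{ac}$ and $z_c$ is $\{\alpha\}$.

\begin{prop}\label{prop:module}
	Every module $M_Q$ has the following properties.
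	\begin{enumerate}[label=\upshape(\roman*)]
	\item If a proper colouring of $M_Q$ respects the standard lists outside $Q$, then some row of $Q$ avoids its own colour and some column of $Q$ avoids $\alpha$. In particular, no proper colouring respects all standard lists.
	\item For every vertex $v$ some proper colouring of $M_Q-v$ respects the standard lists.
	\end{enumerate}
\end{prop}
\begin{proof}
	For (i), note that some $y_a$ and some $y'_c$ are selected. The latter forces $z_c$ to have colour $\alpha$, so row $a$ and column $c$ are as claimed.

	For (ii), let $a$ and $c$ be the coordinates of $v$ if $v\in Q$, let $a=1$ if $v=z_c$, and let $a=c=1$ if $v$ lies in a selector. By Proposition~\ref{prop:selector} we can colour the selectors so that only $y_a$ and $y'_c$ are selected, except that a selector containing $v$ selects nothing. We give $\alpha$ to row $a$ if $y_a$ is selected, and to $z_c$ if $y'_c$ is selected. All remaining vertices get their own colour. Only the edge $q_{ac}z_c$ could be monochromatic. But either one of its ends is the deleted vertex, or one of $y_a$ and $y_c'$ is not selected.
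\end{proof}

The last building block comes from a theorem of Schrijver~\cite{Sch}. For integers $p>2r\geq 2$, consider the graph whose vertices are the $r$-element subsets of $\mathbb Z/p\mathbb Z$ without two consecutive elements, and in which two sets are adjacent if they are disjoint. Schrijver proved that its chromatic number is $p-2r+2$.

Given $m\geq2$ we take $p=6m$ and $r=3m-2$, so that the chromatic number is $6$. For $s\in[m]$ we call $\{6s+1,\dots,6s+5\}$ the \emph{window}~$s$. Its complement is an interval with $2r-1$ elements. Hence exactly one vertex is disjoint from this window, namely the set $I_s$ of all even residues other than $6s+2$ and $6s+4$. Each $I_s$ contains all multiples of $6$, so the vertices $I_1,\dots,I_m$ are pairwise non-adjacent. Let $\Pi$ be the graph obtained by deleting them, and let $N_s\subseteq V(\Pi)$ be the neighbourhood of $I_s$.

A vertex of $\Pi$ is \emph{irregular at $s$} if it omits two consecutive elements of window~$s$. Otherwise it meets this window in $\{6s+1,6s+3,6s+5\}$ or in $\{6s+2,6s+4\}$, and we call it \emph{odd} or \emph{even at~$s$} accordingly.

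\begin{prop}\label{prop:Pi}
	The graph $\Pi$ has the following properties.
	\begin{enumerate}[label=\upshape(\roman*)]
	\item It has at most $(6m)^4$ vertices. No vertex is isolated, and every vertex is irregular at no more than four values of $s$.
	\item In every proper $5$-colouring of $\Pi$ all five colours occur on some $N_s$.
	\item Let $s\in[m]$ and let $\pi_1,\dots,\pi_5$ be distinct colours. If every vertex $I$ gets a colour $\pi_j$ with $6s+j\in I$, then this colouring is proper, and it uses neither $\pi_2$ nor $\pi_4$ on any $N_{s'}$ with $s'\neq s$.
	\end{enumerate}
\end{prop}
\begin{proof}
	A vertex $I$ meets exactly $2r$ of the $2r+4$ pairs of consecutive residues, and the other four pairs determine $I$. This gives both bounds in (i). The translates $I-1$ and $I+1$ are disjoint from $I$. They were not both deleted, because $I_s+2$ omits $6s+6$ and is therefore none of the sets $I_{s'}$. So $I$ is not isolated.

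	If (ii) failed, then the colouring would extend to $I_1,\dots,I_m$, contrary to Schrijver's theorem. In (iii) vertices of the same colour intersect. Moreover, for $s'\neq s$ the members of $N_{s'}$ are disjoint from $I_{s'}$, which contains $6s+2$ and $6s+4$.
\end{proof}

\section{Proof of the main result}

\subsection{The upper bound}
Above the asserted minimum degree every edge lies in a~$K_{t+1}$. A copy of $K_{t+2}$ leads directly to a contradiction with Proposition~\ref{prop:average}. If there is none, then we sort the vertices by their neighbours in a carefully chosen $K_{t+1}$. This gives $t-1$ large independent sets and an odd cycle each of whose vertices has a neighbour in all of them, and this configuration replaces the missing clique. The count along a shortest odd cycle is the one known from the Andr\'asfai--Erd\H os--S\'os theorem~\cite{AES}.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\ref{it:upper}]
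	Let $G=(V,E)$ be a $(t+5)$-critical graph on $n\geq216k$ vertices, where $t\geq35$. Suppose that $\delta(G)>(1-1/t)n$, that is,
	\begin{equation}\label{eq:n}
		n>tD\,.
	\end{equation}
	Since $G$ has an independent set of size at least $n/k$, we have $D\geq216$.

	First we show that $G$ is $K_{t+2}$-free. Suppose that $K=\{x_1,\dots,x_{t+2}\}$ is a clique. Delete a vertex outside $K$ and partition the rest into independent sets $A_1,\dots,A_{t+4}$, numbered so that $x_i\in A_i$ for $i\leq t+2$. By~\eqref{eq:n} we have
	\[
		\sum_{i=1}^{t+4}d(A_i)=(t+4)D-(n-1)\leq4D\,.
	\]
	For $i\leq t+2$ put $A_i'=A_i\cap N(K\setminus\{x_i\})$. Every $x_j$ has at most $d(A_j)$ non-neighbours outside $A_j$, so $\sum_i|A_i\setminus A_i'|\leq4D$. For $i\neq j$ the set $N(A'_i\cup A'_j)$ contains the clique $K\setminus\{x_i,x_j\}$ of order $t$. Proposition~\ref{prop:average} now gives $20D>\frac59(t+1)D$, which is false for $t\geq35$.

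	Next we choose an edge $x_0x_1$ whose ends have as many common non-neighbours as possible, and we denote this number by $\mu$. By~\eqref{eq:n} any $t$ vertices have a common neighbour, so this edge extends to a clique $K=\{x_0,\dots,x_t\}$. For the rest of the proof the indices $i$, $j$, and $h$ range over $\{2,\dots,t\}$. We set
	\[
		X_j=N(K\setminus\{x_j\})\,.
	\]
	These sets are independent and pairwise disjoint, because $G$ is $K_{t+2}$-free. At most $2D-\mu$ vertices lie outside $N(\{x_0,x_1\})$, and hence
	\begin{equation}\label{eq:Xj}
		|X_j|\geq n-(2D-\mu)-(t-2)D>\mu\,.
	\end{equation}
	Every vertex of $N(\{x_0,x_1\})$ is a non-neighbour of at least one of $x_2,\dots,x_t$, and of at least two unless it lies in some $X_j$. Thus $2|N(\{x_0,x_1\})|-\sum_j|X_j|\leq(t-1)D$. Together with $|N(\{x_0,x_1\})|>(t-2)D+\mu$ this yields
	\begin{equation}\label{eq:def}
		\sum_{j}d(X_j)=(t-1)D-\sum_j|X_j|<2(D-\mu)\,.
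	\end{equation}

	Let $Y_j\supseteq X_j$ be the set of vertices with no neighbour in $X_j$. By~\eqref{eq:Xj} and the maximality of $\mu$, the set $Y_j$ is independent. Consequently,
	\[
		P=V\setminus(Y_2\cup\dots\cup Y_t)
	\]
	satisfies $|P|\geq n-(t-1)D>D$, and $G[P]$ is not bipartite, since $\chi(G)>t+1$. Let $C$ be the vertex set of a shortest odd cycle in $G[P]$.

	Every vertex of $C$ has a neighbour in every $X_j$. Let $T_j\subseteq X_j$ be a smallest set containing a neighbour of every vertex of $C$, and put
	\[
		X_j'=X_j\cap N\Big(C\cup\bigcup_{h\neq j}T_h\Big)\,.
	\]
	For $i\neq j$ the set $N(X_i'\cup X'_j)$ contains
	\[
		Z=(K\setminus\{x_i,x_j\})\cup C\cup\bigcup_{h\neq i,j}T_h\,.
	\]
	In a proper $(t-1)$-colouring of $G[Z]$ the clique $K\setminus\{x_i,x_j\}$ would use all colours. Then all of $T_h$ would have the colour of $x_h$ for $h\neq i,j$, and only the colours of $x_0$ and $x_1$ would be left for the odd cycle. So $\chi(G[Z])\geq t$, and Proposition~\ref{prop:average} applies to the $t-1$ sets $X_j$.

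	Let $\nu_j$ be the number of non-adjacent pairs in $C\times X_j$. By the definition of $X'_j$ we have $\sum_j|X_j\setminus X_j'|\leq\sum_j\big(\nu_j+|T_j|\,d(X_j)\big)$, and hence
	\begin{equation}\label{eq:final}
		\sum_j\big(\nu_j+(4+|T_j|)\,d(X_j)\big)>\frac59(t-2)D>18D\,.
	\end{equation}
	If $|C|=3$, then $\sum_j\nu_j\leq3D$ and $|T_j|\leq3$. By~\eqref{eq:def} the left-hand side of~\eqref{eq:final} is then at most $17D$, which is impossible.

	So $\ell=|C|\geq5$. By the minimality of the cycle, every vertex of $P$ has at most two neighbours in $C$. Since $P$ is disjoint from all $X_j$, it follows that
	\[
		\sum_j\nu_j\leq\ell D-(\ell-2)|P|<2D\,.
	\]
	It also follows that every vertex of $P$ is a common non-neighbour of the ends of at least $\ell-4$ edges of the cycle. Therefore $\mu\geq(1-4/\ell)|P|>D/5$, and~\eqref{eq:Xj} and~\eqref{eq:def} give
	\[
		d(X_j)<4|X_j|\qquad\text{and}\qquad\sum_jd(X_j)<\frac85D\,.
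	\]
	Some vertex of $X_j$ has at most $\nu_j/|X_j|$ non-neighbours in $C$. Adding one neighbour for each of them shows $|T_j|\leq1+\nu_j/|X_j|$, and thus $|T_j|\,d(X_j)\leq d(X_j)+4\nu_j$. So the left-hand side of~\eqref{eq:final} is at most
	\[
		5\sum_j\nu_j+5\sum_jd(X_j)<18D\,.
	\]
	This contradiction proves the upper bound.
\end{proof}

\subsection{The lower bound}
We construct a graph that is almost complete $t$-partite and is not $(t+4)$-colourable, but in which almost all edges at every vertex are indispensable. As in Hajnal's example for triangle-free graphs (see~\cite{ES}), a small graph of Kneser type is attached to large independent sets. In our case this graph is $\Pi$. In every colouring it activates one of many list assignments, and each of them creates a monochromatic edge.

The main difficulty is that the auxiliary vertices need many indispensable edges as well. For the modules this comes from Proposition~\ref{prop:module}\,(ii). For $\Pi$ and the vertices that impose the lists we add one more selector, which can move the monochromatic edge to any of them.

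\begin{proof}[Proof of Theorem~\ref{thm:main}\,\ref{it:lower}]
	Here $t\geq8$. Let $b>8(t+4)$ and $L\geq2$ be integers, which we choose at the end. We define a graph $G$ in five steps.

	\smallskip
	\emph{Step 1: the modules.}
	For every type we take $b$ blocks of size $L^2$, each with its module, and all these modules are disjoint. A \emph{task} is a pair $(Q,W)$, where $W$ is a block and $Q$ is either another block or one of the numbers $1$, $2$, $3$. The task \emph{involves} the one or two blocks that appear in it. There are $m=tb(tb+2)$ tasks, and we identify them with the elements of $[m]$.

	\smallskip
	\emph{Step 2: the core.}
	We add the graph $\Pi$ for this value of $m$ and give type $1$ to its vertices. For every task $s$ and every $\sigma\in\Sigma$ we add two adjacent vertices $h_{s\sigma}$ and $p_{s\sigma}$ of equal type. The four types used for $s$ are distinct, and they differ from $1$, from $2$, and from the types of the blocks involved in $s$. This is possible as $t\geq8$. We join $h_{s\sigma}$ to all of $N_s$, and for every $s$ we make the four vertices $p_{s\sigma}$ a clique.

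	The vertices added in this step form the \emph{core}. A vertex is \emph{busy in $s$} if it is one of the eight vertices $h_{s\sigma}$, $p_{s\sigma}$ or a vertex of $\Pi$ that is irregular at $s$. Every vertex is busy in at most four tasks.

	\smallskip
	\emph{Step 3: a selector for the core.}
	For every vertex $u$ of $\Pi$ we fix an edge $e(u)$ of $\Pi$ that contains $u$, and we put $e(h_{s\sigma})=e(p_{s\sigma})=h_{s\sigma}p_{s\sigma}$. Let $\mathcal E$ be the set of all these edges. The two ends of each of them have the same type.

	We add a selector of type $2$ and length $|\mathcal E|$, and we index its vertices $y_a$ as $y_e$ with $e\in\mathcal E$. For every $e\in\mathcal E$ we add two vertices $z_e$ and $z_e'$ of type $2$, and we join each of them to $y_e$ and to both ends of $e$. We put $e(z_e)=e(z'_e)=e$. Let $\Omega$ be the set of vertices added in this step, and write $M_1=M_2=M_3=\Omega$.

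	\smallskip
	\emph{Step 4: the dense part.}
	A vertex $v$ \emph{sees} a block $W$ if $v$ and $W$ have different types, $v\notin M_W$, and $v$ is not busy in any task involving $W$. We join every vertex to all vertices of all blocks that it sees. Note that a vertex sees all but at most eight of the blocks of other types.

	\smallskip
	\emph{Step 5: the lists.}
	Every task $s=(Q,W)$ assigns lists to $M_W$ and $M_Q$. On $M_W$ we take the standard lists with $\alpha$ replaced by $\beta$, and we add $0$ to the lists of the vertices of $W$ outside the first column.

	On $M_Q$ we first define \emph{preliminary lists}. If $Q$ is a block, then these are the standard lists. If $Q\in\{1,2,3\}$, then the selector in $\Omega$ has its standard lists, and the pair $(z_e,z_e')$ has the lists
	\[
		\begin{cases}
		(\emptyset,\{\alpha\})&\text{if $Q=1$,}\\
		(\{\alpha\},\emptyset)&\text{if $Q=2$,}\\
		(\{\gamma\},\{\alpha\})&\text{if $Q=3$ and both ends of $e$ see $W$,}\\
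		(\emptyset,\emptyset)&\text{otherwise.}
		\end{cases}
	\]
	In all cases we then add $0$ to the list of every vertex of $M_Q$ that sees $W$.

	Finally, we join $p_{s\sigma}$ to every vertex of $M_Q\cup M_W$ whose list in the task $s$ does not contain $\sigma$. The ends of each of these edges have different types. This completes the definition of $G$.

	\begin{claim}\label{cl:no}
		The graph $G$ is not $(t+4)$-colourable.
	\end{claim}
	\begin{proof}
		Suppose that $G$ has a proper $(t+4)$-colouring. Since $b>8(t+4)$, for every $i\in[t]$ some colour occurs in more than eight blocks of type $i$. By Step~4 it occurs on no vertex of another type. After renaming the colours we may therefore assume that the colouring is typed.

		Then $\Pi$ is coloured from $\{1\}\cup\Sigma$, and by Proposition~\ref{prop:Pi}\,(ii) there is a task $s=(Q,W)$ such that all these colours occur on $N_s$. So the vertices $h_{s\sigma}$ have their own colours, and the four vertices $p_{s\sigma}$ have distinct spare colours. We rename the spare colours so that $p_{s\sigma}$ has colour $\sigma$. By Step~5 the colouring respects the lists of $s$.

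		We apply Proposition~\ref{prop:module}\,(i) to $M_W$ with $\beta$ in place of $\alpha$. Some row of $W$ avoids its own colour and some column avoids $\beta$. The first vertex of this row has colour $\beta$, and the common vertex of the row and the column has colour $0$. Hence no vertex that sees $W$ has colour $0$ or $\beta$. In particular, the colouring respects the preliminary lists on $M_Q$.

		If $Q$ is a block, then this contradicts Proposition~\ref{prop:module}\,(i). Otherwise some $y_e$ is selected, so both $z_e$ and $z'_e$ have spare colours. The preliminary lists allow this only if $Q=3$, both ends of $e$ see $W$, and these colours are $\gamma$ and $\alpha$. But then neither end of $e$ has a spare colour, and $e$ is monochromatic.
	\end{proof}

	We call a block $W$ \emph{good} for a vertex $u$ if $u$ sees $W$ and, in case $e(u)$ is defined, no end of $e(u)$ is busy in a task involving $W$. All but at most $16$ of the $(t-1)b$ blocks whose type differs from that of $u$ are good for $u$.

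	\begin{claim}\label{cl:yes}
		If $W$ is good for $u$ and $w\in W$ lies outside the first column, then $G-uw$ is $(t+4)$-colourable.
	\end{claim}
	\begin{proof}
		We first choose a task $s=(Q,W)$. If $u$ lies in a module, then $Q$ is the block of this module. We take $Q=1$ if $u$ lies in the selector of $\Omega$ or $u=z_e$ for some $e$, we take $Q=2$ if $u=z'_e$ for some $e$, and we take $Q=3$ if $u$ lies in the core.

		We start from the following typed colouring.
		\begin{itemize}
		\item Put $(\pi_1,\dots,\pi_5)=(1,\gamma,\alpha,0,\beta)$. A vertex $I$ of $\Pi$ gets $\pi_j$ for the least $j\in[5]$ with $6s+j\in I$.
		\item The vertex $h_{s\sigma}$ gets its own colour and $p_{s\sigma}$ gets $\sigma$. For $s'\neq s$ the vertex $h_{s'\sigma}$ gets $\gamma$ and $p_{s'\sigma}$ gets its own colour.
		\item In every selector the guards and the vertices $y_a$ get $\gamma$. All other vertices outside the core get their own colour.
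		\end{itemize}
		By Proposition~\ref{prop:Pi}\,(iii) no edge from Steps~1--3 is monochromatic. Every vertex that is not busy in $s$ has its own colour or $\gamma$.

		We recolour $M_W-w$ by Proposition~\ref{prop:module}\,(ii), with $\beta$ in place of $\alpha$, and give $0$ to~$w$. We also give $0$ to $u$ and make the following further changes.

		\smallskip
		\emph{Case 1: $u$ lies in the module $M_Q$.} We recolour $M_Q-u$ by Proposition~\ref{prop:module}\,(ii).

		\smallskip
		\emph{Case 2: $u$ lies in the selector of $\Omega$.} We recolour the rest of this selector by Proposition~\ref{prop:selector}\,(iii). Nothing is selected, so all $z_e$ and $z'_e$ can keep their own colour.

		\smallskip
		\emph{Case 3: $u\in\{z_e,z'_e\}$.} We recolour the selector of $\Omega$ by Proposition~\ref{prop:selector}\,(ii) so that only $y_e$ is selected, and we give $\alpha$ to the other vertex of $\{z_e,z_e'\}$. The ends of $e$ are not busy in $s$, so they have neither colour $0$ nor colour $\alpha$.

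		\smallskip
		\emph{Case 4: $u$ lies in the core.} Let $e=e(u)=uu'$. Both ends of $e$ see $W$, and neither is busy in $s$. We recolour the selector of $\Omega$ so that only $y_e$ is selected, and we give $\gamma$ to $z_e$ and $\alpha$ to $z'_e$. It remains to colour the core properly so that $u$ has colour $0$ and $u'$ has its own colour.

		If $e=h_{s'\sigma}p_{s'\sigma}$, then $s'\neq s$, and we simply assign these two colours. This is allowed because $0=\pi_4$ does not occur on $N_{s'}$. If $e$ is an edge of $\Pi$, then one end is odd and the other is even at $s$. If $u$ is even, then it may take $\pi_4=0$, and $u'$ already has colour $\pi_1=1$. If $u$ is odd, then we colour $\Pi$ by the same rule as before, but with
		\[
			(\pi_1,\dots,\pi_5)=(\gamma,1,0,\alpha,\beta)\,.
		\]
		Now $u'$ has colour $\pi_2=1$, and $u$ may take $\pi_3=0$. In this situation we give $\pi_4=\alpha$ to all $h_{s'\sigma}$ with $s'\neq s$. By Proposition~\ref{prop:Pi}\,(iii) the core is again properly coloured.

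		\smallskip
		In each case we obtain a typed colouring in which no edge from Steps~1--3 is monochromatic, and which has the following properties.
		\begin{enumerate}[label=(\alph*)]
		\item It respects the lists of $s$, and $p_{s\sigma}$ has colour $\sigma$. For $s'\neq s$ every $p_{s'\sigma}$ other than $u$ has its own colour.
		\item Among the vertices that are not busy in $s$, only $u$ and $w$ have colour $0$, and only vertices of $M_W$ have colour $\beta$.
		\item If $Q$ is a block, then $\alpha$ occurs only in $M_Q$ and on vertices busy in $s$. Otherwise $\alpha$ occurs in no block. In both cases $\gamma$ occurs in no block.
		\end{enumerate}

		Consider an edge from Step~5. If it belongs to the task $s$, then it is properly coloured by (a). Otherwise it joins some $p_{s'\sigma}$ with $s'\neq s$ to a vertex of another type outside the core. By (a) and (b) it can be monochromatic only if it is $uw$.

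		Finally, consider a monochromatic edge from Step~4. It joins a vertex $v$ to a vertex of a block $W'$ seen by $v$. Its ends have different types, so its colour is spare. By (b) and (c) the block $W'$ is involved in $s$, and hence $v$ is not busy in $s$. The colour is not $\gamma$ by (c). If it were $\beta$, then $W'=W$ and $v\in M_W$. If it were $\alpha$, then $W'=Q$ and $v\in M_Q$. Both are impossible, as $v$ sees $W'$. So the colour is $0$, and by (b) the edge is~$uw$.
	\end{proof}

	By Claim~\ref{cl:no} the graph $G$ contains a $(t+5)$-critical subgraph $G'$. This subgraph contains every edge whose deletion makes $G$ colourable with $t+4$ colours. So Claim~\ref{cl:yes} shows that $G'$ is spanning and that
	\begin{equation}\label{eq:degree}
		\delta(G')\geq\big((t-1)b-16\big)L(L-1)\,.
	\end{equation}

	It remains to choose the parameters for a given large $n$. Let $b=\lceil n^{1/9}\rceil$. If every selector has a single guard, then $G$ has
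	\[
		n(L)=tb(L^2+5L+4)+R
	\]
	vertices, where $R$ counts the core and $\Omega$. The number $R$ does not depend on $L$, and Proposition~\ref{prop:Pi}\,(i) gives $R=O(m^4)=O(n^{8/9})$. We take the largest $L$ with $n(L)\leq n$. Then $L=\Theta(n^{4/9})$ and $n-n(L)<tb(2L+6)$.

	By using more guards we can add any number of vertices up to $2tbL+|\mathcal E|$. Since $|\mathcal E|\geq4m\geq6tb$, we can therefore arrange that $G$ has exactly $n$ vertices. Now $tbL^2=n-O(n^{8/9})$, and~\eqref{eq:degree} becomes
	\[
		\delta(G')\geq\frac{t-1}{t}n-O(n^{8/9})=\frac{k-6}{k-5}n-O(n^{8/9})\,.
	\]
	This proves the lower bound and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

We remark that the construction can be combined with Proposition~\ref{prop:pair} to explain the constant in Theorem~\ref{thm:main}. Three spare colours are spent on making an edge between two large classes indispensable. The fourth one, $\gamma$, is spent on the auxiliary vertices that are not in use. This leaves $(k-1)-4=k-5$ colours for the large classes.

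\end{document}
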